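\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Op}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\Fam}{\mathfrak F}
\newcommand{\Fs}{\mathcal F_\sigma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\irr}{irr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem*{proviso}{Proviso}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}

\title{The theorem of the complement without smoothness}
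\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Wilkie's theorem of the complement for continuous functions: an
expansion of the real field by continuous functions is o-minimal as soon as the
number of connected components is bounded in each quantifier-free definable
family. The proof applies to all definably complete fields, and also gives a
criterion for local o-minimality.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

We study the passage from existential formulas to arbitrary formulas in proofs
of o-minimality. Geometric arguments, such as those of Khovanskii~\cite{Kho},
bound the number of connected components of zero sets, and hence of their
projections. They say nothing about the complement of a projection. A theorem of
the complement closes this gap.

The general theorem of this kind is due to Wilkie~\cite{Wil}, who completed a
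strategy of Charbonnel~\cite{Cha}. It says that an expansion of the real field
by $\mathcal C^\infty$ functions is o-minimal if the number of connected
components is bounded in each quantifier-free definable family. It has been
refined in several directions:
\begin{enumerate}
\item Karpinski and Macintyre~\cite{KM} only ask that each basic set be, for
every~$N$, the projection of the zero set of a $\mathcal C^N$ function in the
given class, with a number of variables independent of~$N$.
\item Lion~\cite{Lion} shows that the uniformity of the bounds is automatic for
suitable algebras of smooth functions closed under differentiation.
\item Berarducci and Servi~\cite{BS} make the theorem effective.
\item Fornasiero and Servi~\cite{FS} replace $\R$ by a definably complete Baire
field.
\end{enumerate}
All these results require derivatives of arbitrarily high order. The boundary of
a projection is located by means of Jacobians, and each further projection uses
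up another derivative. To our knowledge, it has been open since~\cite{Wil}
whether the theorem holds for functions that are merely continuous.

We show that it does (Corollary~\ref{cor:wilkie}). In fact the result holds over
every definably complete field, the bounds are needed only for subsets of the
line, and the functions can be replaced by regular closed sets
(Theorem~\ref{thm:omin}). As in the smooth case, every definable set is then
obtained from the existential ones by positive operations and topological
closure. There is a parallel criterion for local o-minimality
(Theorem~\ref{thm:lmin}). Effective bounds, and o-minimality of locally uniform
limits, are derived in \S\ref{sec:further}.

The argument that produces complements is taken from
Fornasiero~\cite[\S5]{For}. Building on~\cite{MS,DMS}, he shows that $\Fs$ sets
are constructible whenever the definable discrete sets are pseudo-finite. One
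exhausts a set by d-compact pieces, uses Baire category to see that the
exhaustion stops locally over a dense open set, and treats the remainder by
induction on its full dimension. His hypothesis concerns all definable sets, as
does that of the recent theorem of And\'ujar Guerrero~\cite{AG} on
$\mathrm{NTP}_2$ structures, so neither result applies here. However,
Fornasiero's argument can be run inside a smaller class of sets, provided that
the class contains the complements of its \emph{closed} members and that its
members without interior are small. We do this in \S\ref{sec:proof}.

The construction of such a class, in \S\ref{sec:thin}, is the new step. Wilkie
approximates a boundary by manifolds that belong to the class under study, and
needs smoothness to project them. We approximate by arbitrary definable open
sets, and ask only that their boundaries be \emph{contained} in small members of
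that class. This property survives projection
(Proposition~\ref{prop:projection}), because an interval in a fibre can
disappear only if its endpoints collide or escape to infinity.

Several other ingredients come from \cite{Cha,Wil}: the class $\E$ defined
below, the stability of bounds under closure, the smallness of limits of small
sets, and the detection of collisions by a closure. We prove the versions that we
need, since our hypotheses are different.

\section{Conventions and notation}

\begin{proviso}
Throughout, $\K$ expands an ordered field and is \textbf{definably complete}:
non-empty bounded definable subsets of $\K$ have suprema.
\end{proviso}

The underlying field is then real closed~\cite{Mil}. Terms, formulas and
semialgebraic sets may involve parameters from~$\K$.

We write $|x|$ for the maximum norm. For $X\subseteq\K^n$ definable and
non-empty, $d_X(x):=\inf\{|x-p|:p\in X\}$. The closure, interior and boundary of
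$X$ are $\cl X$, $\inter X$ and $\bd X:=\cl X\setminus\inter X$. A \textbf{box}
is a product of non-empty bounded open intervals; the one-point space $\K^0$
counts as a box. The fibre of $X\subseteq\K^{n+m}$ over $x\in\K^n$ is~$X_x$. The
letter $\Pi$ denotes a projection onto an initial segment of the coordinates, and
$\pi$ the projection that forgets the last one. Monotone families $(X(t))$ are
indexed by the positive elements of~$\K$.

\begin{definition}
A definable set is \textbf{d-compact} if it is closed and bounded, and
\textbf{pseudo-finite} if it is moreover discrete. It is $\Fs$ if it is the union
of a definable increasing family of d-compact sets. It is \textbf{meager} if it
is covered by a definable increasing family of nowhere dense sets.
\end{definition}

\begin{definition}
$\K$ is \textbf{locally o-minimal} if every definable subset of $\K$ with empty
interior is pseudo-finite.
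\end{definition}
This agrees with the usual definition by \cite[Lemma~6.1]{For}.

\begin{definition}
The \textbf{limit} of $X\subseteq\K^{n+1}$ is
\[
\lim X:=\bigl\{x\in\K^n:(x,0)\in\cl\bigl(X\cap(\K^n\times\K^{>0})\bigr)\bigr\}.
\]
For a definable decreasing family $(G(t))$ of subsets of $\K^n$ we put
\begin{equation}\label{eq:infty}
G(\infty):=\bigcap_t\cl G(t)=\lim\{(x,s):s>0,\ x\in G(1/s)\}.
\end{equation}
\end{definition}
Thus $x\notin G(\infty)$ iff some box around $x$ is disjoint from some~$G(t)$.

\section{Structures with tame existential sets}

\begin{definition}
A \textbf{positive class} is a collection of definable sets that contains the
semialgebraic sets and is closed under finite unions, finite intersections,
products, permutations of coordinates and projections. It has \textbf{uniform
bounds} if, for each member $X\subseteq\K^{m+1}$, there is $N\in\mathbb N$ such
that every fibre $X_x\subseteq\K$ is a union of at most $N$ points and intervals.
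\end{definition}
A set defined from members of a positive class by $\wedge$, $\vee$ and $\exists$
is again a member. In particular, fibres of members are members.

\begin{definition}
A family $\Fam$ of subsets of the spaces $\K^n$ is \textbf{two-sided} if every
$C\in\Fam$, say $C\subseteq\K^n$, satisfies $C=\cl(\inter C)$ and
$\cl(\K^n\setminus C)\in\Fam$.
\end{definition}

\begin{proviso}
From now on, $\K$ is the expansion of its ordered field by a two-sided
family~$\Fam$. We denote by $\E^0$ the smallest positive class containing~$\Fam$,
and by $\E$ the smallest positive class that contains $\Fam$ and is closed under
topological closure.
\end{proviso}
The class $\E$ is the \textbf{Charbonnel closure} of~$\E^0$.

\begin{example}\label{ex:functions}
Every expansion of the field by continuous functions $f:\K^n\to\K$, of various
arities, is of this form. Let $\Fam$ consist of the sets $\{y\ge f(x)\}$ and
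$\{y\le f(x)\}$, whose intersection is the graph of~$f$. By unnesting terms, one
sees that $\E^0$ is the class of sets that are existentially definable in the
language with symbols for the functions. Over a real closed field these are
exactly the projections of zero sets of terms.
\end{example}

\begin{thm}\label{thm:omin}
The following are equivalent:
\begin{enumerate}
\item $\K$ is o-minimal;
\item $\E^0$ has uniform bounds;
\item $\E$ has uniform bounds;
\item every subset of $\K$ that belongs to $\E$ and has empty interior is finite.
\end{enumerate}
Moreover, under these conditions every definable set belongs to~$\E$.
\end{thm}

\begin{thm}\label{thm:lmin}
The following are equivalent:
\begin{enumerate}
\item $\K$ is locally o-minimal;
\item every subset of $\K$ that belongs to $\E$ and has empty interior is
pseudo-finite.
\end{enumerate}
Moreover, under these conditions every definable set with empty interior is
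contained in a member of $\E$ with empty interior.
\end{thm}

Both theorems are proved in \S\ref{sec:proof}.

\begin{corollary}\label{cor:wilkie}
Let $\mathcal R$ be an expansion of the real field by continuous functions
$\R^n\to\R$. Assume that, for every term $\tau(x,y)$, where $x$ and $y$ are
tuples, the number of connected components of $\{y:\tau(x,y)=0\}$ is bounded
independently of~$x$. Then $\mathcal R$ is o-minimal, and its definable sets form
the Charbonnel closure of its existentially definable sets.
\end{corollary}
\begin{proof}
Projecting does not increase the number of connected components. By
Example~\ref{ex:functions}, $\E^0$ has uniform bounds, and
Theorem~\ref{thm:omin} applies.
\end{proof}

\section{Preliminaries}

\subsection{D-compact and pseudo-finite sets}

\begin{fact}[\cite{Mil}]\label{fact:compact}
Intervals are definably connected. Continuous definable maps send d-compact sets
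to d-compact sets. A definable decreasing family of non-empty d-compact sets has
non-empty intersection.
\end{fact}
Hence a continuous definable function attains its minimum on a non-empty
d-compact set. Also, a closed definable set has closed projection if its part
above each box is bounded. We use these consequences without comment.

\begin{fact}[{\cite[\S4.2]{For}}]\label{fact:pf}
A definable set is pseudo-finite iff it is bounded and there is $r>0$ such that
its distinct points are at distance at least~$r$. In particular, finite products
and definable subsets of pseudo-finite sets are pseudo-finite.
\end{fact}

\begin{lemma}\label{lem:window}
Let $C\subseteq\K^{n+1}$ be d-compact, let $V\subseteq\pi(C)$ be a box, and let
$\eps>0$. There are a box $V'\subseteq V$ and $c\in\K$ such that $C_x$ meets
$[c,c+\eps]$ for every $x\in V'$.
\end{lemma}
\begin{proof}
Define $c$ by $c+\eps=\sup\{\min C_x:x\in V\}$. The set
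$\{x\in V:\min C_x>c\}$ is non-empty. It is open, being equal to
$V\setminus\pi(C\cap\{y\le c\})$. Any box $V'$ inside it will do.
\end{proof}

\subsection{Meager sets}

The next fact is due to Hieronymi~\cite{Hie} for $n=1$, and the passage to all
$n$ is in~\cite{FS}. For $\K=\R$ it is the usual Baire category theorem.

\begin{fact}\label{fact:baire}
No box in $\K^n$ is meager.
\end{fact}
So, if a definable increasing family of closed sets covers a box, one of its
members has interior. Note also that the union of two meager sets is meager. The
following is a case of the Kuratowski--Ulam theorem of~\cite{FS}.

\begin{lemma}\label{lem:KU}
If $A\subseteq\K^{n+1}$ is $\Fs$ and has empty interior, then the set of
$x\in\K^n$ such that $A_x$ has interior is meager.
\end{lemma}
\begin{proof}
Write $A=\bigcup_tA(t)$, an increasing union of d-compact sets. The sets
\[
C(t):=\{(x,a):[a,a+1/t]\subseteq A(t)_x\}
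\]
are d-compact and increase with~$t$. If $A_x$ has interior, then
$x\in\pi(C(t))$ for some~$t$, by Fact~\ref{fact:baire}. It remains to see that
$\pi(C(t))$ contains no box. If it did, Lemma~\ref{lem:window} with
$\eps=1/(2t)$ would give $V'$ and $c$ with
$V'\times[c+\eps,c+2\eps]\subseteq A$.
\end{proof}

\begin{lemma}\label{lem:shrink}
Let $(G(t))$ be a definable decreasing family of subsets of $\K^n$ whose
intersection is meager. Assume that, for every $t$ and every box~$V$, the set
$G(t)\cap V$ has interior or is nowhere dense. Then $G(\infty)$ is nowhere dense.
\end{lemma}
\begin{proof}
Otherwise the closed set $G(\infty)$ contains a box~$V$, and every $G(t)$ is
dense in~$V$. Applying the assumption to the boxes inside~$V$, we see that
$\inter G(t)$ is dense in~$V$. So the sets $V\setminus G(t)$ are nowhere dense.
They increase with~$t$, and together with $\bigcap_tG(t)$ they cover~$V$. This
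contradicts Fact~\ref{fact:baire}.
\end{proof}

\subsection{Positive classes}

\begin{lemma}\label{lem:normal}
Let $\A$ be a collection of closed definable sets that contains every $\K^n$ and
is closed under products. The smallest positive class containing $\A$ consists of
the sets $\Pi(C\cap L)$, with $C\in\A$ and $L$ closed and semialgebraic.
\end{lemma}
\begin{proof}
It suffices to show that these sets form a positive class. They are closed under
projection. They include the semialgebraic sets, each of which is a projection of
a closed semialgebraic set.

Let $X_i=\Pi(C_i\cap L_i)$ be non-empty, for $i=1,2$. Write the points of $C_i$
as $(x_i,z_i)$, where $x_i$ is the part kept by~$\Pi$. On
$\K^n\times C_1\times C_2$, with first variable~$x$, impose $(x_i,z_i)\in L_i$
for $i=1,2$, together with one of the closed conditions
\[
x=x_1\vee x=x_2,\qquad x=x_1=x_2,\qquad x=(x_1,x_2),\qquad x=\sigma(x_1),
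\]
where $\sigma$ permutes coordinates. Projecting onto $x$ gives $X_1\cup X_2$,
$X_1\cap X_2$, $X_1\times X_2$ and $\sigma(X_1)$ respectively.
\end{proof}

Let $\E^{j+1}$ be the smallest positive class containing the closures of the
members of~$\E^j$. The finite products of spaces $\K^n$ and members of $\Fam$ are
closed members of $\E^0$ that generate it. Hence $\E^0\subseteq\E^1$, and by
induction $\E^j\subseteq\E^{j+1}$. It follows that $\E=\bigcup_j\E^j$. By
Lemma~\ref{lem:normal}, the members of $\E^{j+1}$ are the sets
\begin{equation}\label{eq:normal}
\Pi(\cl A\cap L),\qquad A\in\E^j,\quad L\text{ closed and semialgebraic}.
\end{equation}
In particular, every member of $\E$ is a projection of a closed definable set,
and so is~$\Fs$.

An \textbf{$N$-alternation} of $Y\subseteq\K$ is a sequence $y_0<\dots<y_{2N}$
such that $y_i\in Y$ exactly when $i$ is even. By definable completeness, a
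definable set $Y$ is a union of at most $N$ points and intervals iff it has no
$N$-alternation.

\begin{lemma}\label{lem:bounds}
If $\E^0$ has uniform bounds, then so has~$\E$.
\end{lemma}
\begin{proof}
Assume that $\E^j$ has uniform bounds. Let $X=\Pi(\cl A\cap L)\subseteq\K^{m+1}$
be as in~\eqref{eq:normal}. Let $Y(x,t,\eps)$ be the set of $y\in\K$ satisfying
\[
\exists z\,\exists p\ \bigl(|z|\le t\ \wedge\ (x,y,z)\in L\ \wedge\ p\in A\
\wedge\ |(x,y,z)-p|<\eps\bigr).
\]
These sets are the fibres of a member of~$\E^j$. So there is $N$ such that none
of them has an $N$-alternation.

Suppose that $y_0<\dots<y_{2N}$ is an $N$-alternation of~$X_x$. Choose $t$ so
that, for each even~$i$, there is $z$ with $|z|\le t$ and
$(x,y_i,z)\in\cl A\cap L$. Then $y_i\in Y(x,t,\eps)$ for all $\eps>0$. For odd
$i$, the d-compact set $\{(x,y_i,z)\in L:|z|\le t\}$ is disjoint from $\cl A$, so
$y_i\notin Y(x,t,\eps)$ for small~$\eps$. Thus some $Y(x,t,\eps)$ has an
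$N$-alternation, a contradiction. Hence $\E^{j+1}$ has uniform bounds.
\end{proof}

\section{Thin sets}\label{sec:thin}

\begin{proviso}
In this section we assume condition (2) of Theorem~\ref{thm:lmin}: every subset
of $\K$ that belongs to $\E$ and has empty interior is pseudo-finite.
\end{proviso}

\subsection{Irregular points}

\begin{definition}
Let $A\subseteq\K^{n+1}$ be definable. Let $G_A(t)$ be the set of $x\in\K^n$ such
that $A_x$ has a point outside $[-t,t]$, or has two distinct points at distance
less than~$1/t$. The set of \textbf{irregular points} of $A$ is
$\irr(A):=G_A(\infty)$.
\end{definition}
By Fact~\ref{fact:pf}, $\bigcap_tG_A(t)$ is the set of $x$ for which $A_x$ is not
pseudo-finite. The definition of $G_A(t)$ uses $A$ only positively. Therefore, if
$A\in\E$, then each $G_A(t)$ belongs to~$\E$, and so does $\irr(A)$
by~\eqref{eq:infty}.

\begin{proposition}\label{prop:irr}
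Let $A\subseteq\K^{n+1}$ be a member of $\E$ with empty interior. Then $\irr(A)$
and $A$ are nowhere dense.
\end{proposition}
\begin{proof}
We use induction on~$n$. Thus we may assume that the subsets of $\K^n$ in $\E$
have interior or are nowhere dense; this is trivial when $n=0$.

By the proviso, a fibre $A_x$ that is not pseudo-finite has interior. So
$\bigcap_tG_A(t)$ is meager, by Lemma~\ref{lem:KU}. Lemma~\ref{lem:shrink} and
the inductive hypothesis show that $\irr(A)$ is nowhere dense.

Suppose that $A$ is dense in a box $V\times(a,b)$. After shrinking~$V$, we have
$0<r<b-a$ such that, for $x\in V$, distinct points of $A_x$ are at distance at
least~$r$. Put
\[
A':=A\cap\bigl(V\times(a,b-r)\bigr).
\]
The set $\pi(A')$ belongs to $\E$ and is dense in~$V$, so it has interior. Since
$A'$ is~$\Fs$, Fact~\ref{fact:baire} gives a d-compact $C\subseteq A'$ whose
projection contains a box. By Lemma~\ref{lem:window}, there are a box
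$V'\subseteq V$ and $c$ such that $A'_x$ meets $[c,c+r/3]$ for all $x\in V'$.

Let $J:=(c+r/3,c+r)$. Since $[c,c+r/3]$ meets $(a,b-r)$, we have
$J\subseteq(a,b)$. By the choice of~$r$, the box $V'\times J$ is disjoint
from~$A$. This contradicts density.
\end{proof}

\begin{definition}
A definable subset of $\K^n$ is \textbf{thin} if it is contained in a subset of
$\K^n$ that belongs to $\E$ and has empty interior.
\end{definition}

\begin{lemma}\label{lem:thin}
\begin{enumerate}
\item Thin sets are nowhere dense, and thin subsets of $\K$ are pseudo-finite.
\item Thinness is preserved by finite unions, products with~$\K$, and
permutations of coordinates.
\item If $X\subseteq\K^{n+1}$ is thin, then so are
$\{(x,1/t):t>0,\ (x,t)\in X\}$ and $\lim X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only the assertion on $\lim X$ is not immediate from Proposition~\ref{prop:irr}
and the proviso. Choose $A\in\E$ with empty interior that contains
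$X\cup(\K^n\times\{0\})$. If a box $V$ is disjoint from $G_A(t)$, then
$V\times(0,1/t)$ is disjoint from~$A$, because $0$ belongs to every fibre of~$A$.
Hence $\lim X\subseteq\irr(A)$, and $\irr(A)$ is thin.
\end{proof}

\subsection{Open sets with thin boundary}

\begin{definition}
$\Op$ is the collection of definable open sets whose boundary is thin.
\end{definition}
The members of $\Op$ are not required to belong to~$\E$.

\begin{proposition}\label{prop:projection}
If $O\subseteq\K^{n+1}$ belongs to~$\Op$, then so does $\pi(O)$.
\end{proposition}
\begin{proof}
Choose $A\in\E$ with empty interior such that $\bd O\subseteq A$. The set
$\pi(O)$ is open and $\irr(A)$ is thin. So it is enough to show that every
$x_0\in\cl\pi(O)\setminus\irr(A)$ lies in~$\pi(O)$.

Take a box $V\ni x_0$ and $t>0$ with $V\cap G_A(t)=\emptyset$, and put $r:=1/t$.
Define
\[
Q:=\bigl\{(x,c):|c|\le t+r,\ \{x\}\times[c,c+r]\subseteq\cl O\bigr\}.
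\]
This set is closed and its last coordinate is bounded, so $\pi(Q)$ is closed.

Let $x\in V\cap\pi(O)$, and let $(a,b)$ be a maximal open interval in~$O_x$,
possibly unbounded. Its finite endpoints lie in $(\bd O)_x\subseteq A_x$. Hence
they lie in $[-t,t]$, and $b-a\ge r$ if both are finite. Put $c:=a$ if $a$ is
finite, $c:=b-r$ if only $b$ is finite, and $c:=0$ otherwise. In each case
$(x,c)\in Q$.

Thus $V\cap\pi(O)\subseteq\pi(Q)$, and therefore $x_0\in\pi(Q)$. This means that
$(\cl O)_{x_0}$ contains an interval. Since $A_{x_0}$ is discrete, that interval
has a point $y\notin A_{x_0}$. Then $(x_0,y)\in\cl O\setminus\bd O=O$.
\end{proof}

The boundary of the union or intersection of two sets is contained in the union
of their boundaries. Lemma~\ref{lem:thin} and
Proposition~\ref{prop:projection} therefore give the following.

\begin{corollary}\label{cor:open}
$\Op$ contains the open semialgebraic sets. It is closed under finite unions,
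finite intersections, products, permutations of coordinates and projections.
\end{corollary}

\subsection{Distance functions}

\begin{definition}
For a definable $X\subseteq\K^n$, put
\[
U(X):=\{(x,\rho)\in\K^{n+1}:\exists p\in X\ |x-p|<\rho\}.
\]
We call $X$ \textbf{gauged} if $U(X)\in\Op$.
\end{definition}
If $X$ is non-empty, then $d_X$ is continuous and its graph is $\bd U(X)$. So a
non-empty $X$ is gauged iff the graph of $d_X$ is thin. Also, $X$ is gauged iff
$\cl X$ is.

\begin{lemma}\label{lem:gauged}
\begin{enumerate}
\item Semialgebraic sets, members of $\Op$, and members of $\Fam$ are gauged.
\item Being gauged is preserved by finite unions, products, permutations of
coordinates and projections.
\item The intersection of two closed gauged sets is gauged.
\item A closed gauged set has thin boundary.
\item The complement of a closed gauged set is a projection of a closed gauged
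set.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $X$ is semialgebraic, then $U(X)$ is open and semialgebraic. If $X\in\Op$,
then $U(X)\in\Op$ by Corollary~\ref{cor:open}. Let $C\in\Fam$, with
$C\subseteq\K^n$. The set $\bd C=C\cap\cl(\K^n\setminus C)$ belongs to~$\E^0$,
and it has empty interior because $C$ is closed. It contains $\bd(\inter C)$, so
$\inter C\in\Op$. Hence $C=\cl(\inter C)$ is gauged.

(2) Permutations are clear. Since we use the maximum norm,
\begin{align*}
U(X\cup Y)&=U(X)\cup U(Y),\\
U(X\times Y)&=\{(x,y,\rho):(x,\rho)\in U(X)\wedge(y,\rho)\in U(Y)\},\\
U(\Pi X)&=\{(x,\rho):\exists z\ (x,z,\rho)\in U(X)\}.
\end{align*}
Now apply Corollary~\ref{cor:open}.

(3) Let $C_1,C_2$ be closed and gauged. We may assume that $C:=C_1\cap C_2$ is
non-empty. By Corollary~\ref{cor:open}, the set
\[
O:=\bigl\{(x,\rho,\eps):\exists p\ \bigl(|x-p|<\rho\wedge(p,\eps)\in U(C_1)
\wedge(p,\eps)\in U(C_2)\bigr)\bigr\}
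\]
belongs to~$\Op$. Fix~$x$, and put $g:=\max(d_{C_1},d_{C_2})$. For $\eps>0$, let
$h(\eps)$ be the distance from $x$ to $\{g<\eps\}$. Then $(x,\rho,\eps)\in O$ iff
$\rho>h(\eps)$. Consequently $(x,h(\eps),\eps)\in\bd O$.

Clearly $0\le h(\eps)\le d_C(x)$. Let $0\le\rho<d_C(x)$. The zero set of $g$
is~$C$, so $g$ has a positive minimum on the d-compact set
$\{p:|x-p|\le\rho\}$. Hence $h(\eps)\ge\rho$ for small~$\eps$. This shows that
$h(\eps)\to d_C(x)$ as $\eps\to0^+$. The graph of $d_C$ is therefore contained in
$\lim(\bd O)$, which is thin by Lemma~\ref{lem:thin}.

(4) Let $C$ be closed and gauged, and let $x\in\bd C$. There are points
$x'\notin C$ arbitrarily close to~$x$, and they satisfy $0<d_C(x')\le|x-x'|$. So
$\bd C$ is contained in the limit of the graph of~$d_C$, which is thin.

(5) Let $C\subseteq\K^n$ be closed, gauged and, as we may assume, non-empty. Put
$O:=\{(x,u):u\,d_C(x)>1\}$. Its boundary is contained in
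$\{(x,1/d_C(x)):x\notin C\}$, which is thin by Lemma~\ref{lem:thin}(3). So
$O\in\Op$, and $\cl O$ is gauged. On $\cl O$ we have $u\,d_C(x)\ge1$, whence
$\pi(\cl O)=\K^n\setminus C$.
\end{proof}

\begin{definition}
$\D$ is the collection of all projections of closed gauged sets.
\end{definition}

\begin{proposition}\label{prop:D}
\begin{enumerate}
\item $\D$ is a positive class that contains $\Fam$ and is closed under
topological closure.
\item The complement of a closed member of $\D$ belongs to~$\D$.
\item Every member of $\D$ with empty interior is thin.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:gauged}, the closed gauged sets include $\Fam$ and the closed
semialgebraic sets, and they are closed under products and intersections. So $\D$
is a positive class, by Lemma~\ref{lem:normal}. Its members are gauged, by
Lemma~\ref{lem:gauged}(2), so their closures are closed gauged sets. This
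proves~(1), and (2) follows from Lemma~\ref{lem:gauged}(5).

For (3), write $X=\Pi(C)$ with $C$ closed and gauged, and put
\begin{equation}\label{eq:exhaust}
X(t):=\Pi\bigl(\{p\in C:|p|\le t\}\bigr),\qquad
\widetilde X:=\{(x,t):t\ge0,\ x\in X(t)\}.
\end{equation}
The sets $X(t)$ are d-compact, increase with~$t$, and have union~$X$. The set
$\widetilde X$ is a closed member of~$\D$, hence gauged. If $X$ has empty
interior, then so has $\widetilde X\subseteq X\times\K$. In that case
$\widetilde X=\bd\widetilde X$ is thin, by Lemma~\ref{lem:gauged}(4). Finally,
\[
X\subseteq\lim\{(x,1/t):t>0,\ (x,t)\in\widetilde X\},
\]
and the right-hand side is thin by Lemma~\ref{lem:thin}(3).
\end{proof}

\section{Proof of Theorems \ref{thm:omin} and \ref{thm:lmin}}\label{sec:proof}

The next proof is the induction of \cite[\S5]{For}, carried out inside~$\D$.

\begin{proposition}\label{prop:complement}
Assume condition (2) of Theorem~\ref{thm:lmin}. Then $\D$ is closed under
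complement.
\end{proposition}
\begin{proof}
Let $X\subseteq\K^n$ belong to~$\D$. Consider the sets $I\subseteq\{1,\dots,n\}$
such that the projection of $X$ onto the coordinates in $I$ has interior. We use
induction on the number of these sets. If there are none, then $X$ is empty, as
one sees from $I=\emptyset$.

Otherwise, choose such an $I$ of maximal size~$d$. After permuting coordinates,
$I=\{1,\dots,d\}$. Write points of $\K^n$ as $(x,y)$ with $x\in\K^d$, and let
$\Pi$ be the projection onto~$x$. With $X(t)$ and $\widetilde X$ as
in~\eqref{eq:exhaust}, define
\[
G(t):=\Pi\bigl(X\setminus X(t)\bigr),\qquad Z:=G(\infty).
\]
The complement of $\widetilde X$ belongs to~$\D$, by
Proposition~\ref{prop:D}(2). Hence so do $\{(x,t):t>0,\ x\in G(t)\}$, each
$G(t)$, and, by~\eqref{eq:infty}, the closed set~$Z$.

\emph{We claim that $Z$ is nowhere dense.} For each coordinate $y_i$ of~$y$, the
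projection of $X$ onto $(x,y_i)$ has empty interior, by the maximality of~$d$. By
Proposition~\ref{prop:D}(3), it is contained in some $A_i\in\E$ with empty
interior. The set $B:=\bigcup_i\irr(A_i)$ is nowhere dense, by
Proposition~\ref{prop:irr}. (If $d=n$, then $B=\emptyset$.)

Let $x\notin B$. Then $X_x$ is contained in the product of the pseudo-finite sets
$(A_i)_x$. By Fact~\ref{fact:pf}, the sets $X_x\setminus X(t)_x$ are d-compact.
They decrease and have empty intersection, so one of them is empty, by
Fact~\ref{fact:compact}. Thus $\bigcap_tG(t)\subseteq B$.

For each box~$V$, the set $G(t)\cap V$ belongs to~$\D$. So it has interior or is
nowhere dense, by Proposition~\ref{prop:D}(3) and Lemma~\ref{lem:thin}(1). The
claim now follows from Lemma~\ref{lem:shrink}.

Put $W:=\Pi^{-1}(Z)$, a closed member of~$\D$. If $x\notin Z$, there are a box
$V\ni x$ and $t$ with $V\cap G(t)=\emptyset$. Over $V$, the set $X$ then
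coincides with the closed set~$X(t)$. Hence $X\setminus W=(\cl X)\setminus W$,
and
\[
\K^n\setminus X=\bigl(\K^n\setminus(\cl X\cup W)\bigr)\ \cup\
\bigl(W\setminus(X\cap W)\bigr).
\]
The first set on the right belongs to~$\D$, by Proposition~\ref{prop:D}(2). The
set $X\cap W\in\D$ is contained in~$X$, and its projection onto the coordinates
in $I$ has no interior, by the claim. By induction its complement belongs
to~$\D$, and so does the second set on the right.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lmin}]
($1\Rightarrow2$) is trivial. Assume~(2). By Propositions~\ref{prop:D}
and~\ref{prop:complement}, $\D$ is a positive class that contains $\Fam$ and is
closed under complement. So it contains every definable set. By
Proposition~\ref{prop:D}(3), every definable set with empty interior is thin,
which is the last assertion of the theorem. Since thin subsets of $\K$ are
pseudo-finite, (1) follows.
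\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:omin}]
($1\Rightarrow2$) is a standard consequence of cell decomposition
\cite[Ch.~3]{vdD}. ($2\Rightarrow3$) is Lemma~\ref{lem:bounds}, and
($3\Rightarrow4$) is trivial.

($4\Rightarrow1$). Theorem~\ref{thm:lmin} applies, and its last assertion shows
that every definable subset of $\K$ with empty interior is finite. Let
$X\subseteq\K$ be definable. Both $\cl X\setminus X$ and $X\setminus\inter X$
have empty interior, so $\bd X$ is finite. As intervals are definably connected,
$X$ is a finite union of points and intervals.

It remains to show that, when $\K$ is o-minimal, every definable subset of $\K^n$
belongs to~$\E$. This is clear for $n=0$; assume it for~$n$. A cell in
$\K^{n+1}$ is defined, by means of $\wedge$, $\exists$ and $<$, from a cell in
$\K^n$ and the graphs of at most two definable functions on it. By cell
decomposition, it suffices to treat the graph $\Gamma$ of a definable function
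$f$ on a subset of~$\K^n$.

By Theorem~\ref{thm:lmin}, $\Gamma\subseteq A$ for some $A\in\E$ with empty
interior. Take a cell decomposition of $\K^{n+1}$ compatible with $\Gamma$
and~$A$. Let $C$ be a cell of the induced decomposition of $\K^n$ that lies in
the domain of~$f$. By induction, $C\in\E$. We show that the graph of $f|_C$
belongs to~$\E$.

If $C$ is open, then no band over $C$ is contained in~$A$. So there are $j\le N$
such that, for all $x\in C$, the fibre $A_x$ has exactly $N$ points and $f(x)$ is
the $j$th of them. The graph of $f|_C$ is then defined by
\[
x\in C\ \wedge\ \exists y_1<\dots<y_N\ \Bigl(y=y_j\wedge\bigwedge_i(x,y_i)\in A\Bigr).
\]
If $C$ is not open, then some coordinate projection $p:\K^n\to\K^{n-1}$ is
injective on~$C$. The set $\Gamma':=\{(p(x),f(x)):x\in C\}\subseteq\K^n$ belongs
to $\E$ by induction. The graph of $f|_C$ is defined by
$x\in C\wedge(p(x),y)\in\Gamma'$.
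\end{proof}

\subsection{Further results}\label{sec:further}

\begin{proviso}
In this subsection, $\mathcal L$ is the language of ordered rings with additional
function symbols, and $\mathcal L$-formulas have no parameters.
\end{proviso}

Since Theorem~\ref{thm:omin} holds in all definably complete fields, it yields
effective bounds. For smooth functions these are due to Berarducci and
Servi~\cite{BS}.

\begin{corollary}
Let $\mathcal L$ be recursive. Let $\beta$ be a recursive function from
existential $\mathcal L$-formulas $\varphi(x,y)$, with $y$ a single variable,
to~$\mathbb N$. Let $T_\beta$ be the theory of definably complete ordered fields
in which the function symbols denote continuous functions, and in which each set
$\{y:\varphi(a,y)\}$ is a union of at most $\beta(\varphi)$ points and intervals.

Then all models of $T_\beta$ are o-minimal. Moreover, from any
$\mathcal L$-formula $\psi(x,y)$ one can compute $N$ such that, in every model of
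$T_\beta$, each set $\{y:\psi(a,y)\}$ is a union of at most $N$ points and
intervals.
\end{corollary}
\begin{proof}
The first assertion follows from Example~\ref{ex:functions} and
Theorem~\ref{thm:omin}. By compactness, there is $N$ such that $T_\beta$ proves
that no set $\{y:\psi(a,y)\}$ has an $N$-alternation. As $T_\beta$ is recursively
axiomatised, we find such an $N$ by enumerating proofs.
\end{proof}

Unlike smoothness, the hypotheses of Theorem~\ref{thm:omin} pass to locally
uniform limits.

\begin{corollary}\label{cor:limits}
Let $\mathcal R$ and $\mathcal R_k$, for $k\in\mathbb N$, be
$\mathcal L$-structures that expand the real field by continuous functions.
Assume that:
\begin{enumerate}
\item for each function symbol~$f$, the functions $f^{\mathcal R_k}$ converge to
$f^{\mathcal R}$ uniformly on compact sets;
\item for each existential $\varphi(x,y)$, with $y$ a single variable, the number
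of connected components of $\{y:\mathcal R_k\models\varphi(a,y)\}$ is bounded
independently of $k$ and~$a$.
\end{enumerate}
Then $\mathcal R$ is o-minimal.
\end{corollary}
\begin{proof}
By Example~\ref{ex:functions} and Theorem~\ref{thm:omin}, it suffices to bound
the alternations of the sets
$Y_a:=\{y:\exists z\ \tau^{\mathcal R}(a,y,z)=0\}$, for each
$\mathcal L$-term~$\tau$. By~(2), there is $N$ such that no set
\[
Y(k,a,t,\eps):=\{y:\exists z\ (|z|\le t\wedge|\tau^{\mathcal R_k}(a,y,z)|\le\eps)\}
\]
has an $N$-alternation.

Suppose that $y_0<\dots<y_{2N}$ is an $N$-alternation of~$Y_a$. Choose $t$ so
that each $y_i$ with $i$ even has a witness $z$ with $|z|\le t$. Choose $\eps>0$
so that $|\tau^{\mathcal R}(a,y_i,z)|>2\eps$ whenever $i$ is odd and $|z|\le t$.
By~(1), $\tau^{\mathcal R_k}\to\tau^{\mathcal R}$ uniformly on compact sets. So,
for large~$k$, the same sequence is an $N$-alternation of $Y(k,a,t,\eps)$, a
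contradiction.
\end{proof}

By Khovanskii's bounds~\cite{Kho}, condition (2) holds when, for each symbol~$f$,
the $f^{\mathcal R_k}$ are total Pfaffian functions whose order and degrees are
bounded independently of~$k$. The Pfaffian chains may vary with~$k$, and the
limits need not be differentiable.

We end with two questions that our method does not answer. Condition (4) of
Theorem~\ref{thm:omin} involves no uniformity, but it does involve closures.

\begin{question}
Can the uniformity in $x$ be dropped from Corollary~\ref{cor:wilkie}, as it can
in the smooth setting of~\cite{Lion}?
\end{question}

\begin{question}
Consider an expansion of the real field by arbitrary closed sets, in which the
existentially definable sets have uniform bounds. Must it be o-minimal?
\end{question}

\begin{thebibliography}{DMS10}

\bibitem[AG26]{AG}
P.~And\'ujar Guerrero.
$\mathrm{NTP}_2$ topological structures.
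arXiv:2604.24522, 2026.

\bibitem[BS04]{BS}
A.~Berarducci and T.~Servi.
An effective version of Wilkie's theorem of the complement and some effective
o-minimality results.
\emph{Ann. Pure Appl. Logic}, 125:43--74, 2004.

\bibitem[Cha91]{Cha}
J.-Y. Charbonnel.
Sur certains sous-ensembles de l'espace euclidien.
\emph{Ann. Inst. Fourier (Grenoble)}, 41:679--717, 1991.

\bibitem[DMS10]{DMS}
A.~Dolich, C.~Miller, and C.~Steinhorn.
Structures having o-minimal open core.
\emph{Trans. Amer. Math. Soc.}, 362:1371--1411, 2010.

\bibitem[vdD98]{vdD}
L.~van den Dries.
\emph{Tame topology and o-minimal structures}.
London Math. Soc. Lecture Note Ser. 248, Cambridge University Press, 1998.

\bibitem[For10]{For}
A.~Fornasiero.
Tame structures and open cores.
arXiv:1003.3557, 2010.

\bibitem[FS10]{FS}
A.~Fornasiero and T.~Servi.
Definably complete Baire structures and Pfaffian closure.
\emph{Fund. Math.}, 209:215--241, 2010.

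\bibitem[Hie13]{Hie}
P.~Hieronymi.
An analogue of the Baire category theorem.
\emph{J. Symbolic Logic}, 78:207--213, 2013.

\bibitem[KM99]{KM}
M.~Karpinski and A.~Macintyre.
A generalization of Wilkie's theorem of the complement, and an application to
Pfaffian closure.
\emph{Selecta Math. (N.S.)}, 5:507--516, 1999.

\bibitem[Kho91]{Kho}
A.~G. Khovanskii.
\emph{Fewnomials}.
Transl. Math. Monogr. 88, American Mathematical Society, 1991.

\bibitem[Lio02]{Lion}
J.-M. Lion.
Finitude simple et structures o-minimales.
\emph{J. Symbolic Logic}, 67:1616--1622, 2002.

\bibitem[Mil01]{Mil}
C.~Miller.
Expansions of dense linear orders with the intermediate value property.
\emph{J. Symbolic Logic}, 66:1783--1790, 2001.

\bibitem[MS99]{MS}
C.~Miller and P.~Speissegger.
Expansions of the real line by open sets: o-minimality and open cores.
\emph{Fund. Math.}, 162:193--208, 1999.

\bibitem[Wil99]{Wil}
A.~J. Wilkie.
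A theorem of the complement and some new o-minimal structures.
\emph{Selecta Math. (N.S.)}, 5:397--421, 1999.

\end{thebibliography}

\end{document}
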